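\documentclass[10pt]{article}
\usepackage{amsmath,amsfonts,latexsym,amssymb}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newcommand{\proof}{{\sc Proof : }}
\newcommand{\qed}{{\sc Q.e.d.}}
\newcommand{\grf}{\pi_1(S)}
\newcommand{\PSL}{PSL(2,\mathbb C)}
\newcommand{\Rep}{{\rm Rep}(S)}
\newcommand{\AH}{{\rm AH}(S)}
\newcommand{\QF}{{\rm QF}(S)}
\newcommand{\MCG}{\mathcal M(S)}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title{Kleinian Surface Groups, the Mapping Class Group and the Measure of the Boundary of Quasi-Fuchsian Space.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $S$ be an oriented surface of genus $g$ with $p$ punctures, and assume that $d=3g-3+p$ is positive. We consider the non elementary representations of $\grf$ in $\PSL$ for which the loops around the punctures are parabolic. This article compares two classes of such representations.
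\begin{itemize}
\item {\sc Kleinian surface groups.} These are the discrete and faithful ones. Their conjugacy classes form a closed set $\AH$.
\item {\sc Quasi-Fuchsian representations.} These are the quasiconformal conjugates of the holonomies of finite area hyperbolic structures on $S$. Their conjugacy classes form a connected open set $\QF\subset\AH$. When $S$ is closed, they are exactly the Anosov representations in $\PSL$.
\end{itemize}
Both sets lie in one connected component of the space of conjugacy classes. We call it $\Rep$. It is a complex manifold of dimension $2d$, on which the Mapping Class Group $\MCG$ acts.

In \cite{L}, Labourie proves that Hitchin and maximal symplectic representations are {\em well displacing}: translation lengths grow at least linearly with word length. He deduces that $\MCG$ acts properly on these representations, and that their energy functionals are proper on Teichm\"uller space. In his setting these properties hold on entire components, and so does discreteness. In $\PSL$ they hold on $\QF$ and break down on its boundary, although discreteness persists there. The following is known.
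\begin{itemize}
\item The boundary $\partial\QF$ is equal to $\AH\setminus\QF$. This is the Density Conjecture of Bers, Sullivan and Thurston for surface groups, see Brock, Canary and Minsky \cite{BCM}.
\item For $S$ closed, the energy functional of a Kleinian surface group is proper if and only if the group is quasi-Fuchsian. This is due to Goldman and Wentworth \cite{GW}.
\item The action of $\MCG$ on the boundary is far from proper, see Souto and Storm \cite{SoSt} and the survey \cite{Ca}.
\item The boundary is topologically wild. Bromberg \cite{Br} and Magid \cite{Ma} have shown that $\AH$ is not locally connected, for the punctured torus and for closed surfaces respectively.
\end{itemize}
It is then natural to ask whether this boundary has positive volume. In Sullivan's dictionary, this is the counterpart of the question whether the boundary of the Mandelbrot set has positive area. As far as we know, it was open for every surface, including the punctured torus. Our main result answers it.

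\begin{theorem}\label{main}
The boundary of $\QF$ has Lebesgue measure zero in $\Rep$. In other words, almost every Kleinian surface group is quasi-Fuchsian.
\end{theorem}

We now describe some consequences.

\subsubsection{Discreteness almost surely implies that the energy is proper}

Let $S$ be closed and let $J$ be a point of Teichm\"uller space $\mathcal T(S)$. The {\em energy} $e_\rho(J)$ is the infimum of the energies, with respect to $J$, of the $\rho$-equivariant maps from $\widetilde S$ to $\mathbb H^3$. Up to a null set, all the properties studied in \cite{L} follow from discreteness alone.

\begin{coro}\label{dicho}
Almost every element of $\Rep$ either is quasi-Fuchsian or has dense image in $\PSL$. In particular, if $S$ is closed, almost every element of $\Rep$ with discrete image is Anosov, is well displacing and has a proper energy functional.
\end{coro}

Goldman has conjectured that $\MCG$ acts ergodically outside quasi-Fuchsian space, see \cite{Go3} and \cite{Ca}. For the parallel conjecture in $PSL(2,\mathbb R)$, we refer to March\'e and Wolff \cite{MW} and to the recent work of Lin \cite{Lin} and Wan \cite{Wan}. The set $\partial\QF$ is invariant, so ergodicity on $\Rep\setminus\QF$ requires Theorem \ref{main}. What remains of the conjecture concerns representations with dense image only.

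\subsubsection{Bers boundaries are null}

For $J$ in $\mathcal T(S)$, let $\mathcal Q(J)\simeq\mathbb C^d$ be the space of bounded holomorphic quadratic differentials on $(S,J)$. Bers \cite{Be} realises Teichm\"uller space as a bounded domain $\mathcal B(J)$ of $\mathcal Q(J)$, called the {\em Bers slice}.

\begin{theorem}\label{bers}
For almost every $J$ in $\mathcal T(S)$, the boundary of $\mathcal B(J)$ has Lebesgue measure zero in $\mathcal Q(J)$. If $S$ is the punctured torus or the four times punctured sphere, the boundary of $\mathcal B(J)$ has zero area for every $J$.
\end{theorem}

\subsubsection{The method}

The Mapping Class Group preserves a volume on $\Rep$. With respect to it, the pairs made of a Kleinian surface group and a pants decomposition of bounded length have finite total volume modulo $\MCG$. This is the unfolding in Fenchel--Nielsen coordinates familiar from the work of Wolpert \cite{Wo} and Mirzakhani \cite{Mir}. A degenerate end carries infinitely many such decompositions, and we conclude at once that the groups with exactly one degenerate end form a null set. This is a mass transport argument. Ab\'ert and Biringer \cite{AB} use the same principle to study the ends of unimodular random manifolds.

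When both ends are degenerate, we move along the $3$-manifold from one end to the other, and obtain a volume preserving return map. We show that its derivative grows exponentially. This is a form of the inflexibility of McMullen \cite{Mc} and of Brock and Bromberg \cite{BB}. We derive it from the vanishing of $L^2$ cohomology, an idea used by Kapovich \cite{Ka} for fixed points of pseudo-Anosov classes.

One would then like to argue as Bowen and Ruelle \cite{BR} do for hyperbolic sets which are not attractors. The obstacle is that the manifolds may contain arbitrarily short geodesics, near which the return map has unbounded distortion. We prove that an elementary move costs only a power of the shortest length, and that the logarithm of the total cost is integrable. A rescaling in the style of Brody and Zalcman at a density point then yields a holomorphic family of Kleinian groups, which contradicts Sullivan's rigidity.

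\subsubsection{Comments and extensions}

The proof uses the invariant volume on the whole of $\Rep$. For this reason we do not obtain Theorem \ref{bers} for {\em every} $J$ when $d\geq 2$, nor its analogue for Schottky space. We expect both statements to be true. We do not obtain a bound on Hausdorff dimension either.

\subsubsection{Outline of the paper}
\begin{itemize}
\item {\sc 2. Kleinian surface groups.} We state the results that we quote, and introduce walls.
\item {\sc 3. Volume and short pants decompositions.} We prove the finiteness statement (Proposition \ref{count}) and treat singly degenerate groups.
\item {\sc 4. Walls and cohomology.} We compare the norms of a tangent vector measured at three distant walls (Proposition \ref{three}).
\item {\sc 5. Elementary moves.} We estimate the distortion of a change of marking (Proposition \ref{chain}).
\item {\sc 6. Doubly degenerate groups.} We construct the return map and prove Theorem \ref{main}.
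\item {\sc 7. Dense images and Bers slices.} We prove Corollary \ref{dicho} and Theorem \ref{bers}.
\end{itemize}

\section{Kleinian surface groups}

A {\em curve} is an isotopy class of essential, non peripheral, simple closed curves on $S$. A pants decomposition consists of $d$ disjoint curves. An {\em edge} is a pair of pants decompositions, its {\em vertices}, which differ by an elementary move. The two vertices share $d-1$ curves. The remaining two curves meet once in a one-holed torus, or twice in a four-holed sphere.

We write $\phi\rho=\rho\circ\phi^{-1}$ for the action of $\MCG$, and we fix a torsion free subgroup $\Gamma$ of finite index in $\MCG$. It acts freely on $\QF$. Therefore the fixed points of a non trivial element of $\Gamma$ form a proper analytic subset of $\Rep$.

\subsection{Ends}

Let ${\rm AH}^*$ be the set of those $\rho$ in $\AH$ for which every non trivial, non peripheral element is loxodromic. Its complement in $\AH$ lies in countably many proper analytic subsets of $\Rep$, hence is null.

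For $\rho$ in ${\rm AH}^*$, let $M=M_\rho=\mathbb H^3/\rho(\grf)$. Let $M^0$ be the complement in $M$ of standard neighbourhoods of the cusps, and let $S_0$ be a compact core of $S$. Each curve has a geodesic representative in $M$.

\begin{theorem}\label{ends}{\sc [Thurston \cite{Th}], [Bonahon \cite{Bo}]}
Let $\rho$ be in ${\rm AH}^*$. Then $M^0$ is homeomorphic to $S_0\times\mathbb R$, and each of its two ends is either geometrically finite or degenerate.
\begin{itemize}
\item A geometrically finite end faces a marked Riemann surface of the same type as $S$, its conformal boundary. If both ends are geometrically finite, $\rho$ is quasi-Fuchsian.
\item If an end is degenerate, infinitely many pants decompositions have all their lengths in $M$ bounded by the Bers constant of $S$.
\item A degenerate end has a minimal filling ending lamination $\nu$. Curves whose geodesics exit this end accumulate projectively only on measured laminations with support $\nu$.
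\item If both ends are degenerate, the two ending laminations are distinct and the limit set is the whole sphere.
\end{itemize}
\end{theorem}

We say $\rho$ is {\em singly} or {\em doubly degenerate} according to the number of degenerate ends. The orientations of $S$ and $M$ distinguish an {\em upper} and a {\em lower} end. The manifold $M_{\phi\rho}$ is $M_\rho$ with another marking, and it has the same upper end.

We use Minsky's a priori bounds in the following form. It is obtained by resolving a hierarchy of Masur and Minsky \cite{MM} which joins the two ending laminations, see Section 5 and Lemma 7.9 of \cite{Mi}.

\begin{theorem}\label{minsky}{\sc [Minsky]}
There is a constant $L$, depending only on $S$, with the following property. If $\rho$ is doubly degenerate, there is a bi-infinite path of edges whose curves all have length at most $L$ in $M_\rho$. The geodesics of these curves exit the lower end in one direction and the upper end in the other.
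\end{theorem}

We fix such an $L$, greater than the Bers constant. A curve is {\em short} for $\rho$ if its length is at most $L$. A pants decomposition or an edge is {\em short} if all its curves are. We take the cusp neighbourhoods deep enough that all short geodesics lie in the interior of $M^0$.

Finally, we need the following rigidity statement.

\begin{theorem}\label{sullivan}{\sc [Sullivan]}
Let $h$ be a holomorphic map from a ball to $\Rep$ with values in $\AH$. If one of its values is doubly degenerate, then $h$ is constant.
\end{theorem}

Indeed, the members of a holomorphic family of discrete faithful representations are quasiconformally conjugate \cite{Su2}. A finitely generated Kleinian group whose limit set is the sphere has no non trivial quasiconformal deformation \cite{Su1}.

\subsection{Walls}

Let $\rho$ be doubly degenerate. A {\em wall} is a compact connected subset $K$ of $M^0$ whose interior in $M^0$ contains $S_0\times[0,1]$, for some product structure on $M^0$. The complement of a wall has exactly two unbounded components. A set lies {\em above} or {\em below} $K$ if it is contained in the upper or in the lower one. We use the same words for a pants decomposition or an edge, referring to the union of its geodesics.

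\begin{lemma}\label{order}
A family of pairwise disjoint walls is totally ordered by the relation ``lies above''.
\end{lemma}
\proof Let $K$ and $\hat K$ be disjoint walls. The union of $K$ with the two unbounded components of its complement is connected and joins the two ends. It therefore meets $\hat K$. As $\hat K$ is connected, it lies above or below $K$, say above. Then the union of $K$ with the region below it is connected and misses $\hat K$, so that it lies below $\hat K$. Antisymmetry and transitivity follow. \qed

\medskip
We say that a short edge {\em crosses} $K$ if it lies neither above nor below $K$.

\begin{lemma}\label{cross}
Only finitely many short edges cross a given wall.
\end{lemma}
\proof Suppose that infinitely many edges $e_k$ do. A compact set meets only finitely many short geodesics. After extracting a subsequence, we find curves $\gamma_k$ in $e_k$ which exit one end, say the upper one. Each $e_k$ also contains a curve $\gamma'_k$ which is not above $K$. Extracting again, the sequence $\gamma'_k$ is constant or exits the lower end.

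The intersection number of $\gamma_k$ and $\gamma'_k$ is at most $2$. In the limit, a measure on the upper ending lamination has zero intersection with a curve, or with a measure on the lower ending lamination. Both are excluded by Theorem \ref{ends}. \qed

\section{Volume and short pants decompositions}

\subsection{The invariant volume}\label{volume}

The top power of Goldman's complex symplectic form \cite{Go1}, \cite{Go2} is an invariant holomorphic volume form $\Omega$ on $\Rep$. We denote by $\mu$ the associated measure. It belongs to the Lebesgue class.

We recall the complex Fenchel--Nielsen coordinates associated to a pants decomposition $P$, see \cite{Ko}, \cite{Ta}. They are defined where the curves of $P$ are neither parabolic nor trivial and the pants groups are irreducible. This set is the complement of a proper analytic subset, and it contains ${\rm AH}^*$.

For $\rho$ in ${\rm AH}^*$, each $\gamma$ in $P$ has a complex length $\ell_\gamma\in\mathbb C/2i\pi\mathbb Z$ with positive real part. A fibre of the map $(\ell_\gamma)_{\gamma\in P}$ consists of a bounded number of orbits of the group $(\mathbb C/2i\pi\mathbb Z)^d$ of complex twists along $P$. Let $\tau_\gamma$ be the twist parameters. The Dehn twist along $\gamma$ adds $\pm\ell_\gamma$ to $\tau_\gamma$. Up to a constant factor,
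\begin{equation}\label{wolpert}
\Omega=\bigwedge_{\gamma\in P}d\ell_\gamma\wedge d\tau_\gamma .
\end{equation}
On the Fuchsian locus this is Wolpert's formula \cite{Wo}, and it extends by analytic continuation.

\subsection{Counting}

If $P$ is short for $\rho$, we define its {\em weight} by
$$
w(\rho,P)=1+\sum_{\gamma\in P}\log^+\frac{1}{{\rm Re}\,\ell_\gamma(\rho)} .
$$
Let $\mathcal Z$ be the set of pairs $(\rho,P)$ such that $\rho$ is in ${\rm AH}^*$ and $P$ is short for $\rho$. The group $\Gamma$ acts diagonally on $\mathcal Z$ and preserves $w$.

\begin{proposition}\label{count}
Let $\mathcal A$ be a Borel subset of $\mathcal Z$ which meets each $\Gamma$-orbit at most once. Then
$$
\int \sum_{P:\,(\rho,P)\in\mathcal A}w(\rho,P)\ d\mu(\rho)<\infty .
$$
\end{proposition}
\proof There are finitely many $\Gamma$-orbits of pants decompositions, so we may assume that only the orbit of some $P_0$ occurs. For each $P$ in this orbit, choose $\phi_P$ in $\Gamma$ with $\phi_P(P)=P_0$, and set
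$$
A_P=\{\phi_P\rho\ :\ (\rho,P)\in\mathcal A\}.
$$
By hypothesis the sets $A_P$ are disjoint, and their union $A$ meets each orbit of the stabiliser of $P_0$ in $\Gamma$ at most once. Since $\mu$ is invariant, the integral to be estimated is $\int_A w(\rho,P_0)\,d\mu$.

Choose $N>0$ such that $\Gamma$ contains the $N$-th powers of the Dehn twists along $P_0$. We cut $A$ into countably many pieces and move them by products of these powers. This maps $A$ injectively into the set where, for all $\gamma$ in $P_0$,
$$
0<{\rm Re}\,\ell_\gamma\leq L,\qquad 0\leq{\rm Re}\,\tau_\gamma<N\,{\rm Re}\,\ell_\gamma ,
$$
and it does not change the integral. The imaginary parts range over circles, and the logarithm is integrable near $0$. The result follows from Equation (\ref{wolpert}). \qed

\begin{coro}\label{section}
Let $A$ be a Borel subset of ${\rm AH}^*\setminus\QF$ which meets each $\Gamma$-orbit at most once. Then $\mu(\Gamma A)=0$.
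\end{coro}
\proof We apply Proposition \ref{count} to the set of all $(\rho,P)$ in $\mathcal Z$ with $\rho$ in $A$. By Theorem \ref{ends}, the integrand is infinite at every point of $A$. Hence $\mu(A)=0$. \qed

\subsection{Singly degenerate groups}

\begin{proposition}\label{singly}
The set of singly degenerate representations is null.
\end{proposition}
\proof The conformal boundary is an equivariant Borel map from this set to the disjoint union of the Teichm\"uller spaces of $S$ with its two orientations. The group $\Gamma$ acts freely and properly on the target, which therefore has a Borel subset meeting each orbit exactly once. We apply Corollary \ref{section} to the preimage of this subset. \qed

\section{Walls and cohomology}

In this section $\rho$ is doubly degenerate and $M=M_\rho$. Let $E$ be the flat bundle over $M$ with fibre $\mathfrak{sl}(2,\mathbb C)$ and holonomy ${\rm Ad}\,\rho$. Each point of $\mathbb H^3$ determines an inner product on $\mathfrak{sl}(2,\mathbb C)$, and this defines the canonical metric on $E$. We write $\Vert\ \Vert$ for the $L^2$ norm of $E$-valued forms. The tangent space $T_\rho\Rep$ consists of the classes in $H^1(M,E)$ which vanish on the cusps.

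\subsection{The spectral gap}

As $M$ is complete, $\mathcal D=d+d^*$ is essentially self-adjoint on compactly supported $E$-valued forms. The Weitzenb\"ock formula of Matsushima and Murakami \cite{MaMu} bounds the Laplacian $\mathcal D^2$ from below on $1$-forms by a universal positive constant. This is the positivity behind Weil's rigidity theorem, see also \cite{MP}.

The same bound holds for $0$-forms, because $d$ commutes with the Laplacian and $E$ has no non zero flat section. Since $E$ is self-dual, the Hodge star gives it in degrees $2$ and $3$. Thus there is a universal $a>0$ such that $\mathcal D$ is invertible on $L^2$, with $\Vert\mathcal D^{-1}\Vert\leq 1/4a$. In particular, every closed $L^2$ form $\beta$ is the differential of $\mathcal D^{-1}\beta$.

The next lemma is the classical argument of Combes and Thomas \cite{CT}.

\begin{lemma}\label{decay}
Let $\beta$ be an $L^2$ form, and let $K$ be a set at distance at least $D$ from the support of $\beta$. Then
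$$
\Vert\mathcal D^{-1}\beta\Vert_{L^2(K)}\leq\frac{e^{-aD}}{2a}\Vert\beta\Vert .
$$
\end{lemma}
\proof Let $f$ be the minimum of $D$ and the distance to the support of $\beta$. It is bounded and $1$-Lipschitz. Hence $e^{af}\mathcal De^{-af}$ differs from $\mathcal D$ by an operator of norm at most $2a$, and its inverse has norm at most $1/2a$. This inverse sends $e^{af}\beta=\beta$ to $e^{af}\mathcal D^{-1}\beta$. \qed

\subsection{Three walls}

A {\em step function} for a wall $K$ is a smooth function $\chi$ on $M$ with the following properties. It is equal to $0$ below $K$ and to $1$ above $K$. The support of $d\chi$ meets $M^0$ only inside $K$. In each cusp, $\chi$ is constant along the geodesic rays which run out the cusp. Every wall has a step function.

Let $\vert\ \vert$ be a norm on $T_\rho\Rep$. We say that $K$ {\em controls} this norm with constant $C_0$ if there is a step function $\chi$ for $K$ such that every $\xi$ in $T_\rho\Rep$ satisfies the two conditions below.
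\begin{itemize}
\item[(a)] If $\eta$ is a closed form which represents $\xi$ on the interior of $K$, then $\vert\xi\vert\leq C_0\Vert\eta\Vert_{L^2(K)}$.
\item[(b)] The class $\xi$ has a smooth closed representative $\omega$ on $M$ which vanishes on the cusps and satisfies $\Vert d\chi\wedge\omega\Vert\leq C_0\vert\xi\vert$.
\end{itemize}
Every wall controls every norm with some constant. For (a), the interior of $K$ contains a connected open set which carries $\pi_1(M)$, and the periods of a closed form on this set are continuous for the $L^2$ norm. For (b), we choose representatives of a basis which vanish on the cusps, and extend linearly.

\begin{proposition}\label{three}
Let $K_{-1}$, $K_0$, $K_1$ be three walls, listed in increasing order, at mutual distance at least $D>0$ in $M$. Assume that $K_j$ controls a norm $\vert\ \vert_j$ with constant $C_0$. Then for every $\xi$ in $T_\rho\Rep$,
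$$
\vert\xi\vert_0\leq\frac{C_0^2\,e^{-aD}}{2a}\big(\vert\xi\vert_{-1}+\vert\xi\vert_1\big).
$$
\end{proposition}
\proof Let $\chi_j$ be the step function for $K_j$. Let $\omega_{-1}$ and $\omega_1$ be the representatives given by (b) for $K_{-1}$ and $K_1$. We write $\omega_1-\omega_{-1}=ds$, and we set
$$
\omega=\omega_{-1}+d(\chi_0s),\qquad \alpha=(\chi_{-1}-\chi_1)\,\omega .
$$
The form $\omega$ represents $\xi$. It coincides with $\omega_{-1}$ on the support of $d\chi_{-1}$, and with $\omega_1$ on the support of $d\chi_1$. Therefore
$$
d\alpha=\beta,\quad\hbox{where}\quad \beta=d\chi_{-1}\wedge\omega_{-1}-d\chi_1\wedge\omega_1 .
$$
The closed form $\beta$ is supported in $K_{-1}\cup K_1$, and $\Vert\beta\Vert\leq C_0(\vert\xi\vert_{-1}+\vert\xi\vert_1)$.

We claim that $\alpha$ is in $L^2$. Its restriction to $M^0$ has compact support. Let us represent a cusp as the quotient of the horoball $\{y\geq1\}$ of the upper half space by a translation. There $s$ is flat. It is thus a multiple of the generator of the translations, so that $\vert s\vert=O(1/y)$. Moreover $\omega=s\,d\chi_0$ in the cusp, and $\vert d\chi_0\vert=O(y)$. It follows that $\alpha$ is bounded in the cusp. Its support there lies over a compact part of $\{y=1\}$, hence has finite volume. The claim is proved.

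Let $\eta=\mathcal D^{-1}\beta$. The form $\alpha-\eta$ is closed and in $L^2$, hence exact. On $K_0$ we have $\alpha=\omega$. Thus $\eta$ is closed on the interior of $K_0$ and represents $\xi$ there. We conclude by (a) and Lemma \ref{decay}. \qed

\section{Elementary moves}

The aim of this section is to show that the cost of a change of marking along a path of short edges is polynomial in the inverses of the lengths.

We fix generators of $\grf$, and we view $\mathcal R={\rm Hom}(\grf,SL(2,\mathbb C))$ as a set of tuples of matrices, with the Euclidean norm $\vert\ \vert$. Every Kleinian surface group lifts to $\mathcal R$. A {\em change of marking} is a map from $\mathcal R$ to itself of the form
$$
\sigma\mapsto u\,(\sigma\circ\psi^{-1})\,u^{-1},
$$
where $u$ is a fixed matrix and $\psi$ is a fixed automorphism of $\grf$ induced by a mapping class. For $\lambda\geq1$, we say that a map $\Phi$ is {\em $\lambda$-tame at $\sigma$} if
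$$
\vert\sigma'-\sigma\vert\leq1/\lambda\ \Longrightarrow\ \vert\Phi(\sigma')-\Phi(\sigma)\vert\leq\lambda\vert\sigma'-\sigma\vert .
$$
If $\Phi$ is $\lambda$-tame at $\sigma$ and $\Phi'$ is $\lambda'$-tame at $\Phi(\sigma)$, then $\Phi'\circ\Phi$ is $\lambda\lambda'$-tame at $\sigma$.

We also fix a finite set of edges, called {\em standard}, which meets every $\MCG$-orbit of edges. Throughout this section $\varepsilon$ lies in $]0,1/2]$. A quantity is {\em moderate} if it is at most $\varepsilon^{-C}$, where $C$ depends only on the choices just made and on the exponents in the hypotheses.

\subsection{Adapted markings}

We shall use a compactness property twice. The discrete faithful characters of a non abelian free group form a closed set of irreducible characters. Hence a bounded family of such characters is relatively compact among irreducible characters. In particular it is represented by a bounded family of homomorphisms.

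\begin{lemma}\label{adapt}
Let $\sigma\in\mathcal R$ lift an element of ${\rm AH}^*$. Let $e$ be a short edge whose curves have length at least $\varepsilon$. Then some change of marking takes $e$ to a standard edge and $\sigma$ to an element of moderate norm.
\end{lemma}
\proof We may assume that $e$ is standard. We cut $S$ along the $d-1$ curves shared by its two vertices. The pieces are pairs of pants, together with a one-holed torus or a four-holed sphere $Y$.

The character of a pair of pants is determined by its three boundary traces, which are bounded. The character of $Y$ is determined by its boundary traces and by the traces of three interior curves, two of which belong to $e$. The Fricke relation is a monic quadratic equation for the third trace, so this trace is bounded as well. By the compactness property, the restriction of $\sigma$ to each piece is conjugate to a bounded homomorphism.

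The representation $\sigma$ is recovered from these bounded homomorphisms and from one gluing matrix for each cutting curve $\gamma$. This matrix conjugates a bounded matrix $A$, which represents $\gamma$ on one side, to the bounded matrix which represents $\gamma$ on the other side. The eigenvalues of $A$ differ by at least $\varepsilon$. Both matrices are therefore diagonalised by matrices of moderate norm, and in these bases the gluing matrix is diagonal.

A Dehn twist along $\gamma$ fixes $e$ and multiplies the gluing matrix by $A$. Since $A$ is loxodromic of length at most $L$, a suitable power of the twist makes the diagonal matrix bounded. All the gluing matrices are then moderate. Up to conjugation, the images of the generators are fixed words in the gluing matrices and the generators of the pieces. \qed

\subsection{Changing the marking}

\begin{lemma}\label{move}
Let $\sigma\in\mathcal R$ lift an element of ${\rm AH}^*$. Let $\Phi$ be a change of marking such that $\sigma$ and $\Phi(\sigma)$ have moderate norm. Assume that the mapping class of $\Phi$ sends a vertex $P$ of a standard edge to a vertex of a standard edge. Assume also that the curves of $P$ have length between $\varepsilon$ and $L$ for $\sigma$. Then $\Phi$ is $\lambda$-tame at $\sigma$ for a moderate $\lambda$.
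\end{lemma}
\proof The multitwists along $P$ have finite index in the stabiliser of $P$. The mapping class of $\Phi$ is therefore a multitwist along $P$ followed by an element of a fixed finite set. The elements of this finite set and their inverses act on $\mathcal R$ by fixed polynomial maps. These maps preserve moderate norms, and they are tame with moderate constant at points of moderate norm. We may thus assume that
$$
\Phi(\sigma')=u\,(\sigma'\circ\theta)\,u^{-1},
$$
where $\theta$ is a multitwist along $P$, with exponents $n_\gamma$. We choose the automorphism $\theta$ so that it sends each generator to a word of bounded length in the generators and in the powers $\gamma^{n_\gamma}$.

We first bound the exponents. Fix $\gamma$ in $P$, and write $n=n_\gamma$, $\ell=\ell_\gamma$ and $A=\sigma(\gamma)$. Let $\langle\gamma,b\rangle$ and $\langle\gamma,c\rangle$ be the two pants groups adjacent along $\gamma$ in the universal cover. Let $U=\sigma(b)$ and $V=\sigma(c)$. By the compactness property, $\tr[A,U]$ and $\tr[A,V]$ stay at a definite distance from $2$.

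We diagonalise $A$ by a matrix of moderate norm. In the new basis the entries $U_{ij}$ and $V_{ij}$ are moderate, and
$$
U_{12}U_{21}\,(e^{\ell/2}-e^{-\ell/2})^2=2-\tr[A,U].
$$
Hence $1/\vert U_{12}\vert$ and $1/\vert U_{21}\vert$ are moderate, and the same is true for $V$. With a suitable sign convention, $\theta(bc)$ is conjugate to $b\gamma^nc\gamma^{-n}$. The trace of $\Phi(\sigma)(bc)$, which is moderate, is then equal to
$$
U_{11}V_{11}+U_{22}V_{22}+U_{21}V_{12}\,e^{n\ell}+U_{12}V_{21}\,e^{-n\ell}.
$$
It follows that $e^{\vert n\vert{\rm Re}\,\ell}$ is moderate. Since ${\rm Re}\,\ell\geq\varepsilon$, there is a moderate number $m$ such that
$$
\vert n\vert\leq m,\qquad \vert A^k\vert\leq m\quad\hbox{for all }\vert k\vert\leq\vert n\vert .
$$

We now perturb $A$ to a matrix $A'$. Suppose for instance that $n\geq0$. Expanding the product $(A+(A'-A))^n$, we get
$$
\vert A'^n-A^n\vert\leq m\big((1+m\vert A'-A\vert)^n-1\big).
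$$
The right hand side is at most $2m^3\vert A'-A\vert$ as soon as $\vert A'-A\vert\leq m^{-2}$. We deduce that $\sigma\circ\theta$ has moderate norm, and that the map $\sigma'\mapsto\sigma'\circ\theta$ is tame at $\sigma$ with moderate constant.

It remains to bound the conjugation by $u$. Let $A_1$ and $U_1$ be the images of $\gamma$ and $b$ under $\sigma\circ\theta$. The four matrices $1,A_1,U_1,A_1U_1$ have moderate norm. They form a basis of the space of $2\times2$ matrices, with determinant $\pm(\tr[A,U]-2)$. Their conjugates by $u$ have moderate norm, because $\Phi(\sigma)$ has. Hence conjugation by $u$ is a linear map of moderate norm. \qed

\begin{proposition}\label{chain}
For every $H$, there is a constant $C$ with the following property. Let $\sigma\in\mathcal R$ lift an element $\rho$ of ${\rm AH}^*$. Let $\Phi$ be a change of marking with mapping class $\phi$, such that $\vert\sigma\vert\leq H$ and $\vert\Phi(\sigma)\vert\leq H$. Let $e_0,\ldots,e_k$, with $k\geq1$, be a path of short edges with successive vertices $P_0,\ldots,P_{k+1}$. Assume that $e_0$ and $\phi(e_k)$ are standard. Then $\Phi$ is $\lambda$-tame at $\sigma$, where
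$$
\log\lambda=C\sum_{i=0}^{k+1}w(\rho,P_i).
$$
\end{proposition}
\proof Let $\Phi_0$ be the identity and let $\Phi_k=\Phi$. For $0<i<k$, let $\Phi_i$ be given by Lemma \ref{adapt} for the edge $e_i$, applied with the greatest admissible $\varepsilon$.

For $1\leq i\leq k$, let $\varepsilon_i$ be the minimum of $1/2$ and the lengths of the curves of $P_{i-1}$, $P_i$ and $P_{i+1}$. The edges $e_{i-1}$ and $e_i$ share the vertex $P_i$. By Lemma \ref{move}, $\Phi_i\circ\Phi_{i-1}^{-1}$ is $\varepsilon_i^{-C'}$-tame at $\Phi_{i-1}(\sigma)$, for a constant $C'$ independent of $\sigma$ and of the path. The result follows by composition. \qed

\section{Doubly degenerate groups}

The set $\partial\QF=\AH\setminus\QF$ consists of the singly degenerate groups, the doubly degenerate groups and the null set $\AH\setminus{\rm AH}^*$. In view of Proposition \ref{singly}, Theorem \ref{main} is a consequence of the following result.

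\begin{theorem}\label{doubly}
The set of doubly degenerate representations is null.
\end{theorem}

We assume throughout this section that this set has positive measure, and we derive a contradiction.

\subsection{The return map}

\subsubsection{Choice of a cross section}

We start with a compact set $B$ of doubly degenerate representations with $\mu(B)>0$. We shall replace it several times by a compact subset of positive measure.

We first arrange that $B$ lies in a holomorphic chart in which $\Omega$ is the standard volume form of $\mathbb C^{2d}$, and over which $\mathcal R$ has a holomorphic section $\rho\mapsto\sigma_\rho$. Norms, derivatives and balls $\mathbb B(\rho,r)$ refer to this chart. We fix $\delta>0$ such that the closed $\delta$-neighbourhood of $B$ is contained in the chart. We also arrange that one pants decomposition $P_*$ is short for all $\rho$ in $B$.

For an integer $R$, let $N_R(\rho)$ be the closed $R$-neighbourhood of the geodesics of $P_*$, for the path metric of $M_\rho^0$. These compact sets exhaust $M^0_\rho$. To each $\rho$ in $B$, we associate the following data.
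\begin{itemize}
\item An integer $R$ such that $K(\rho)=N_R(\rho)$ is a wall.
\item An integer $C_0$ such that $K(\rho)$ controls the norm of the chart with constant $C_0$.
\item The set $\mathcal E$ of short edges which cross $K(\rho)$. It is finite by Lemma \ref{cross}.
\item An integer $R'\geq R$ such that $K'(\rho)=N_{R'}(\rho)$ contains the geodesics of all the edges in $\mathcal E$.
\end{itemize}
These data range over a countable set. They can be chosen in a Borel way, since the marked manifolds $M_\rho$ vary continuously for the geometric topology on the doubly degenerate locus \cite{AC}. After shrinking $B$, we may assume that they do not depend on $\rho$. We add $\mathcal E$ to the set of standard edges.

For $\rho$ in $B$, a {\em return} of $\rho$ is an element $\phi$ of $\Gamma$ such that $\phi\rho$ lies in $B$. In that case $K(\phi\rho)$ and $K'(\phi\rho)$ are walls in the same manifold $M_\rho$. The short edges for $\rho$ which cross $K(\phi\rho)$ are those of $\phi^{-1}(\mathcal E)$. The wall $K(\phi\rho)$ controls the norm $\xi\mapsto\vert D_\rho\phi(\xi)\vert$ with constant $C_0$.

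\begin{lemma}\label{locfin}
A compact subset of $M_\rho$ meets $K'(\phi\rho)$ for only finitely many returns $\phi$.
\end{lemma}
\proof By compactness of $B$, the images of the generators under $\phi\rho$ are represented by loops of uniformly bounded length, based at a point of $K'(\phi\rho)$. The diameter of $K'(\phi\rho)$ is uniformly bounded too. If this wall meets a given compact set, the loops can be based at a fixed point of $M_\rho$ while keeping bounded length. By discreteness there are finitely many possibilities for these loops. As $\rho$ is faithful, they determine $\phi$. \qed

\medskip
We now fix $D>0$ so large that $C_0^2e^{-aD}/2a\leq1/4$. By Lemma \ref{locfin}, each $\rho$ has a finite set of returns $\phi$ for which $K'(\phi\rho)$ is within distance $D$ of $K'(\rho)$. We choose a subset of $B$ of positive measure on which this finite set is constant. We then choose a density point of this subset which is fixed by no non trivial element of $\Gamma$. A small ball around this point is disjoint from its images by the non trivial elements of the finite set. Shrinking $B$ a last time, we obtain:
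\begin{itemize}
\item[$(*)$] For every $\rho$ in $B$, the walls $K'(\phi\rho)$ associated to distinct returns $\phi$ are at distance at least $D$ from each other in $M_\rho$.
\end{itemize}

\subsubsection{The next wall}

By $(*)$ and Lemma \ref{order}, the returns of $\rho$ are totally ordered by the position of the walls $K(\phi\rho)$. The region between two walls is relatively compact. By Lemma \ref{locfin}, the returns are therefore ordered like an interval of $\mathbb Z$.

The set of those $\rho$ in $B$ for which the identity is the lowest return meets each $\Gamma$-orbit at most once. By Corollary \ref{section}, its saturation is null. The same is true with the highest return. Hence, for almost every $\rho$ in $B$, the returns form an increasing sequence $\{\phi_n\}_{n\in\mathbb Z}$ with $\phi_0=1$. We define the {\em return map} by
$$
F(\rho)=\phi_1\rho .
$$
It is a Borel bijection of a subset of full measure of $B$, and $F^n(\rho)=\phi_n\rho$. On each set of a countable partition it coincides with an element of $\Gamma$. It therefore preserves the finite measure $\mu\vert_B$.

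\subsection{The derivative grows exponentially}

\begin{proposition}\label{growth}
For almost every $\rho$ in $B$ and every $n\geq1$, the derivative $D_\rho\phi_n$ has norm at least $3^{n-1}$.
\end{proposition}
\proof The determinant of $D_\rho\phi_1$ has modulus one. Hence there is a unit vector $\xi$ such that $\vert D_\rho\phi_1(\xi)\vert\geq1$. Let $x_n=\vert D_\rho\phi_n(\xi)\vert$. We apply Proposition \ref{three} to three consecutive walls. By the choice of $D$,
$$
4x_n\leq x_{n-1}+x_{n+1}.
$$
Since $x_1\geq x_0=1$, an induction gives $x_{n+1}\geq3x_n$ for all $n\geq1$. \qed

\subsection{The distortion is integrable}

\begin{proposition}\label{integrable}
There is a Borel function $\Lambda\geq1$ on $B$, with $\log\Lambda$ integrable, such that for almost every $\rho$ in $B$,
$$
\phi_1\big(\mathbb B(\rho,\delta/\Lambda(\rho))\big)\subset\mathbb B(F(\rho),\delta).
$$
\end{proposition}
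\proof Let $K_0=K(\rho)$ and $K_1=K(\phi_1\rho)$. We say that a short pants decomposition is {\em intermediate} for $\rho$ if it lies above $K_0$ and below $K_1$. Let
$$
W(\rho)=\sum_{P\ {\rm intermediate}}w(\rho,P).
$$
Suppose that $P$ is intermediate for $\rho$ and that $\phi(P)$ is intermediate for $\phi\rho\in B$. Then $\phi=\phi_n$ for some $n$, and $P$ lies between the walls of index $n$ and $n+1$. This forces $n=0$. Thus the pairs $(\rho,P)$ with $P$ intermediate meet each $\Gamma$-orbit at most once. By Proposition \ref{count}, the function $W$ is integrable.

Consider now the path given by Theorem \ref{minsky}, oriented upwards. Its edges lie below $K_0$ near one end and above $K_1$ near the other. Let $e$ be the last edge which is not above $K_0$. It shares a vertex with the next edge, so it is not below $K_0$ either. Hence $e$ belongs to $\mathcal E$. Its geodesics lie in $K'(\rho)$, which is below $K_1$ by $(*)$.

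Let $e'$ be the first edge after $e$ which is not below $K_1$. In the same way $e'$ crosses $K_1$, so that $\phi_1(e')$ belongs to $\mathcal E$. Every interior vertex of the subpath from $e$ to $e'$ belongs to an edge above $K_0$ and to an edge below $K_1$. It is therefore intermediate. After erasing loops, we may assume that these vertices are distinct. The two extreme vertices have uniformly bounded weight, since $\mathcal E$ is finite and $B$ is compact.

Let $\Phi$ be a change of marking with mapping class $\phi_1$ which sends $\sigma_\rho$ to $\sigma_{F(\rho)}$, up to the signs of the matrices. Both elements have uniformly bounded norm. By Proposition \ref{chain}, $\Phi$ is $e^{C(1+W(\rho))}$-tame at $\sigma_\rho$, with $C$ independent of $\rho$.

Finally, the section $\rho\mapsto\sigma_\rho$ and the projection from $\mathcal R$ to conjugacy classes are uniformly Lipschitz near the compact sets involved. We may thus take $\Lambda=e^{C'(1+W)}$ for a large constant $C'$. \qed

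\subsection{Proof of Theorem \ref{doubly}}

For $\rho$ in $B$, we write $\rho_n=F^n(\rho)$ and $\Lambda_n=\Lambda(\rho_n)$. By the ergodic theorem, for every integer $N$ and almost every $\rho$, the limit
$$
\kappa_N(\rho)=\lim_{n\rightarrow\infty}\frac1n\sum_{0\leq j<n,\ \Lambda_j>N}\log\Lambda_j
$$
exists. The functions $\kappa_N$ decrease with $N$, and their integrals tend to zero because $\log\Lambda$ is integrable. We can therefore choose $\rho$ and $N$ such that
\begin{itemize}
\item $\rho$ is a Lebesgue density point of $B$,
\item Propositions \ref{growth} and \ref{integrable} hold at every point of its $F$-orbit,
\item $\kappa_N(\rho)<\log(3/2)$.
\end{itemize}
Let $r_n$ be the greatest radius such that
$$
\phi_j\big(\mathbb B(\rho,r_n)\big)\subset\mathbb B(\rho_j,\delta)\quad\hbox{for all } 0\leq j\leq n .
$$
The maps $\phi_j$ are holomorphic. By the Schwarz Lemma and Proposition \ref{growth},
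\begin{equation}\label{upper}
r_n\leq\delta\,3^{1-n}.
\end{equation}
The Schwarz Lemma also shows that $\phi_n$ maps $\mathbb B(\rho,r_n/\Lambda_n)$ into $\mathbb B(\rho_n,\delta/\Lambda_n)$. By Proposition \ref{integrable},
\begin{equation}\label{lower}
r_{n+1}\geq r_n/\Lambda_n .
\end{equation}

We claim that infinitely many integers $n$ satisfy both
\begin{equation}\label{good}
\Lambda_n\leq N\quad\hbox{and}\quad r_{n+1}<r_n/2 .
\end{equation}
Suppose not. For $n$ large, the ratio $r_n/r_{n+1}$ is then at most $2$ when $\Lambda_n\leq N$. By Inequality (\ref{lower}), it is at most $\Lambda_n$ otherwise. We obtain
$$
\limsup_{n\rightarrow\infty}\frac1n\log\frac1{r_n}\leq\log2+\kappa_N(\rho)<\log3 ,
$$
which contradicts Inequality (\ref{upper}).

For $n$ satisfying (\ref{good}), we define a holomorphic map on the unit ball of $\mathbb C^{2d}$ by
$$
h_n(z)=\phi_n(\rho+r_nz).
$$
It takes values in $\mathbb B(\rho_n,\delta)$. By Montel's Theorem, a subsequence converges locally uniformly to a holomorphic map $h$. The point $h(0)$ belongs to the compact set $B$, so it is doubly degenerate.

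We show that $h$ is not constant. Since $r_{n+1}<r_n/2$, the map $\phi_{n+1}$ does not send $\mathbb B(\rho,r_n/2)$ into $\mathbb B(\rho_{n+1},\delta)$. By Proposition \ref{integrable} at the point $\rho_n$,
$$
\sup_{\vert z\vert\leq1/2}\vert h_n(z)-h_n(0)\vert\geq\frac{\delta}{\Lambda_n}\geq\frac{\delta}{N}.
$$
This inequality passes to the limit.

We show that $h$ takes values in $\AH$. Otherwise, as $\AH$ is closed, there is a fixed ball $O$ inside the unit ball such that $h_n(O)$ misses $\AH$ for all large $n$ in the subsequence. Since $\AH$ is invariant, the ball $\rho+r_nO$ misses $B$. But $r_n$ tends to zero, and $\rho$ is a density point of $B$. This is impossible.

The existence of $h$ contradicts Theorem \ref{sullivan}. This proves Theorem \ref{doubly}, and hence Theorem \ref{main}. \qed

\section{Dense images and Bers slices}

\subsection{Proof of Corollary \ref{dicho}}

The manifold $\Rep$ is connected and contains faithful representations. Hence the non faithful ones lie in countably many proper analytic subsets. The squared trace of a curve is a non constant holomorphic function, so it is almost nowhere real.

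Let $\rho$ be faithful, with some squared trace which is not real. Its image is neither virtually solvable, nor relatively compact, nor conjugate into $PGL(2,\mathbb R)$. By the classification of closed subgroups of $\PSL$, this image is discrete or dense. By Theorem \ref{main}, outside a null set, the first case occurs only if $\rho$ is quasi-Fuchsian.

When $S$ is closed, a quasi-Fuchsian representation is convex cocompact. It is then Anosov and well displacing, and its energy functional is proper by \cite{GW} or \cite{L}. \qed

\subsection{Proof of Theorem \ref{bers}}

Let $\mathcal Q$ be the total space of the bundle over $\mathcal T(S)$ with fibre $\mathcal Q(J)$. Solving the Schwarzian equation associates a holonomy representation to each point of $\mathcal Q$, and this holonomy depends real analytically on the point. By Bers \cite{Be}, the holonomy map is a diffeomorphism from the union of the slices $\mathcal B(J)$ onto $\QF$, and it sends each $\partial\mathcal B(J)$ into $\partial\QF$.

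Consider the open subset of $\mathcal Q$ where the holonomy lies in $\Rep$. Let $\mathcal U$ be its connected component which contains the slices. It contains their boundaries as well. The Jacobian of the holonomy map is real analytic on $\mathcal U$ and does not vanish identically. Therefore the holonomy map is a local diffeomorphism almost everywhere on $\mathcal U$, and the preimage of a null set is null. By Theorem \ref{main}, the union of the sets $\partial\mathcal B(J)$ is null in $\mathcal Q$. The first assertion follows from Fubini's Theorem.

Assume now that $d=1$. Then $\mathcal T(S)$ is a disk, and $\mathcal Q$ is identified with the bundle of projective structures over it. This is a holomorphic bundle of affine lines, hence is isomorphic to $\mathcal T(S)\times\mathbb C$. The projective structure on one boundary component of a quasi-Fuchsian manifold depends holomorphically on the two conformal boundaries. When the first one $J$ is fixed, it is injective in the second. Thus the slices $\mathcal B(J)$ move by a holomorphic motion.

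By S\l odkowski's Theorem \cite{Sl}, any two slices are then related by a quasiconformal homeomorphism of the plane. Such a homeomorphism sends boundary to boundary and preserves sets of zero area. Since one boundary has zero area, all of them do. \qed

\end{document}
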